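\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Ca}{\mathcal C}
\newcommand{\Ma}{\mathfrak M}
\newcommand{\Lip}{\mathrm{Lip}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Modulation Groups and Carleson's Theorem]{Discrete Analogues in Harmonic Analysis: The Modulation Groups That Satisfy Carleson's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson's theorem, Lie's polynomial Carleson theorem, and the discrete analogue due to Fragkos and Krause each concern a translation-invariant group of modulations. We determine all such groups for which the theorem holds. On $\Z^D$ the phases must be polynomials of bounded degree on the residue classes of a fixed modulus; for every other group the trivial logarithmic bound is attained. On $\R^D$, for $C^1$ modulations, the answer is larger: polynomials may be multiplied by sines and cosines with finitely many arbitrary frequencies. We prove the corresponding extension of Lie's theorem for all $1<p<\infty$. In both settings, Carleson's theorem is equivalent to a uniform bound on scalar oscillatory integrals. We also obtain a Wiener--Wintner theorem for the associated ergodic singular integrals.
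\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Maximally modulated singular integrals originate in the theorem of Carleson and Hunt on Fourier series \cite{Car,H}. Stein proposed replacing the linear phases by polynomials. After the work of Stein and Wainger on polynomials without linear terms \cite{SW2}, his conjecture was proved by Lie on the line \cite{L} and by Zorin-Kranich in all dimensions \cite{Z}. On the integers, Krause \cite{K1} bounded the operators
\begin{equation}\label{mono}
\sup_\lambda\Big|\sum_{m\neq0}f(x-m)\frac{e(\lambda m^d)}{m}\Big|,\qquad e(t):=e^{2\pi it}.
\end{equation}
This was extended in \cite{KR,K2}, and very recently Fragkos and Krause \cite{FK} treated all polynomials of bounded degree.

This paper determines how far the passage from linear phases to larger groups of modulations can go. Let $\G$ be $\Z^D$ or $\R^D$; integrals over $\Z^D$ are sums. A \emph{modulation group} is a group $\Theta$ of unimodular functions on $\G$, under pointwise multiplication, which is invariant under translations. When $\G=\R^D$ we require its members to be $C^1$. Call $K$ a \emph{standard kernel} if
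\[
|\partial^\gamma K(y)|\lesssim|y|^{-D-|\gamma|}\quad(|\gamma|\le2),\qquad \int_{\{y\in\R^D:\,a<|y|<b\}}K=0\quad(0<a<b),
\]
and define
\[
\Ca_\Theta f(x):=\sup_{\theta\in\Theta}\ \sup_{0<a<b}\Big|\int_{a<|y|\le b}f(x-y)\theta(y)K(y)\,dy\Big|.
\]
These operators have the symmetry of Carleson's operator: multiplying $f$ by $\theta(-\,\cdot)$, $\theta\in\Theta$, does not change $\Ca_\Theta f$. The modulations in \eqref{mono} generate the modulation group of all polynomial phases of degree at most $d$.

For a finite set $\Omega\subset\R^D$ and $d\ge1$, let $V(\Omega,d)$ be the real span of
\[
y^\gamma\cos(2\pi\omega\cdot y),\quad y^\gamma\sin(2\pi\omega\cdot y),\qquad|\gamma|\le d,\ \omega\in\Omega\cup\{0\}.
\]

\begin{theorem}\label{MAIN}
Let $\Theta$ be a modulation group on $\G=\Z^D$ or $\R^D$. The following are equivalent.
\begin{itemize}
\item[(i)] $\displaystyle\sup_{\theta\in\Theta}\sup_{0<a<b}\Big|\int_{a<|y|\le b}\theta(y)\frac{y}{|y|^{D+1}}\,dy\Big|<\infty$.
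\item[(ii)] $\Theta\subset\{e(P):P\in V(\Omega,d)\}$ for some $d$ and some finite $\Omega\subset\R^D$, where $\Omega\subset\mathbb Q^D$ if $\G=\Z^D$.
\item[(iii)] $\Ca_\Theta$ is bounded on $L^p(\G)$ for every standard kernel and every $1<p<\infty$.
\end{itemize}
\end{theorem}

For polynomials in one variable, (i) is the estimate of Stein and Wainger \cite{SW1} on $\R$, and that of Arkhipov and Oskolkov \cite{AO} on $\Z$. Both preceded the corresponding Carleson theorems by decades. Theorem \ref{MAIN} says that, for modulation groups, this scalar condition is the only obstruction.

On $\R^D$, the implication (ii)$\Rightarrow$(iii) enlarges the class of phases in \cite{L,Z}. For instance, it bounds
\[
\sup_{\lambda\in\R^4}\Big|\,\mathrm{p.v.}\!\int f(x-t)\,e\big(\lambda_1t+\lambda_2t^2+\lambda_3\sin t+\lambda_4t\cos(\sqrt2\,t)\big)\frac{dt}{t}\Big|.
\]
Such phases lie outside the axiomatic Carleson theorem of \cite{BDJST}. Its axioms make the correlation between distinct modulations decay on large balls, whereas $e(\lambda\sin t)$ typically has non-zero mean.

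On $\Z^D$, condition (ii) says that, for some $q$, the phases are polynomials of bounded degree on each coset of $q\Z^D$. Here (ii)$\Rightarrow$(iii) follows at once from \cite{FK}, and the new assertion is the converse. It holds in a strong form.

\begin{theorem}\label{dich}
Let $\Theta$ be a modulation group on $\Z^D$ which does not satisfy (ii), and put $S_N(\theta):=\sum_{0<|m|\le N}\theta(m)m/|m|^{D+1}$. Then
\[
\sup_{\theta\in\Theta}|S_N(\theta)|\approx_\Theta\log N\quad\text{for all large }N.
\]
Moreover, some $\theta$ in the pointwise closure of $\Theta$ has $\limsup_N|S_N(\theta)|/\log N>0$.
\end{theorem}

So any $o(\log N)$ bound for the scalar sums already implies the full Carleson theorem. The discrete and continuous theories also separate as widely as possible. The group of modulations $e(\lambda\cos y+\mu\sin y)$ satisfies Carleson's theorem on $\R$, but on $\Z$ it admits no improvement over the triangle inequality beyond a constant factor.

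Our estimates have the following consequence in ergodic theory.

\begin{theorem}\label{pointwise}
Let $\Theta$ satisfy the conditions of Theorem \ref{MAIN}, and let $K$ be a standard kernel. Let $(T^y)_{y\in\G}$ be a measurable measure-preserving action on a standard probability space $X$, and let $f\in L^p(X)$, $1<p<\infty$. Then for almost every $w\in X$ the limit
\[
\lim_{N\to\infty}\int_{1\le|y|\le N}f(T^yw)\theta(y)K(y)\,dy
\]
exists for all $\theta\in\Theta$ simultaneously.
\end{theorem}

For polynomial phases this is contained in \cite{BJT,FK}. By Theorem \ref{dich}, the conclusion fails with $f=1$ and a Riesz kernel for every other pointwise closed modulation group on $\Z^D$. The classification concerns groups only. It does not decide the question for a family, such as the Lipschitz nilsequences in \cite[\S1.3]{FK}, which is not contained in one of the groups in (ii).

\medskip
The paper is organized as follows.

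\S\ref{s:over} outlines the argument and its sources, and \S\ref{s:pre} collects the results we quote;

\S\ref{s:sq} and \S\ref{s:max} bound a singular integral along scales where its input has small averages;

\S\ref{s:TT} selects the modulations which correlate with $f$, and \S\ref{s:app} approximates them;

\S\ref{s:comp} proves (ii)$\Rightarrow$(iii);

\S\ref{s:conv} proves the remaining implications and Theorem \ref{dich};

\S\ref{s:pw} proves Theorem \ref{pointwise}.

\section{Proof Overview}\label{s:over}

For (ii)$\Rightarrow$(iii) on $\R^D$ we follow the scheme of Fragkos and Krause \cite[\S1.2]{FK}, giving full proofs. For each point and phase $P$, the scales are grouped according to the last scale at which $e(P)f$ has a local average of size $\delta$. On such a group of scales the singular integral of a \emph{fixed} function is $O(\delta^\eta)$ in $L^q$, with $\eta$ independent of $q$. Orthogonality and an inverse theorem reduce the supremum over $P$ to $\delta^{-C}$ fixed functions, on average. For large $q$ the union bound costs less than $\delta^{-\eta/2}$.

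We supply two ingredients. The first is an inverse theorem for $V(\Omega,d)$, valid at every scale and with no Diophantine condition on $\Omega$. Correlated phases may differ by a continuum of quasi-periodic functions, which do not become constant at smaller scales. We handle this continuum by a Taylor expansion in its parameters. The second is a short proof of the $\delta^\eta$ estimate. In place of the stopping time of \cite{FK} we use convexity, in the manner of the local time of a martingale or the density of the area integral \cite{G}.

For (i)$\Rightarrow$(ii), note that (i) survives averaging over $\theta$ and fails for the indicator of a half-space. We show that if (ii) fails, then averages and limits of modulations produce essentially such an indicator. On $\Z^D$ the half-space comes from an absolute value on a finitely generated field. The duality between shift-invariant groups and ideals, and the link between valuations and half-spaces, are familiar from algebraic dynamics \cite{Sch,ELMW}. On $\R^D$ the half-space comes either from an unbounded exponential, or from a blow-up at the origin and Runge's theorem.

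\section{Preliminaries}\label{s:pre}

\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$. The constants $C,c>0$ may depend on $D,K,\Omega,d$ and on the exponent $r$ below. Dependence on the large exponent $q$ is always shown. We let $M$ be the uncentered maximal operator over open cubes, and $M_rf:=(M|f|^r)^{1/r}$. An \emph{amplitude} is a Lipschitz function $A$ supported in $B(0,10)$, and $\|A\|_\Lip:=\|A\|_\infty+\|\nabla A\|_\infty$. The \emph{size} of $g$ at the point $x$ and scale $s\in\Z$ is
\[
\sigma_s(g,x):=\sup_{\|A\|_\Lip\le20^{-D}}\Big|\int g(x+2^sy)A(y)\,dy\Big|\le Mg(x).
\]
A \emph{bump family} is a sequence $(\psi_s)$ with
\[
\operatorname{supp}\psi_s\subset B(0,10\cdot2^s),\qquad\int\psi_s=0,\qquad|\psi_s|+2^s|\nabla\psi_s|\lesssim2^{-sD}.
\]
By Calder\'on--Zygmund theory, $\sup_{a\le b}|\sum_{s=a}^b\psi_s*g|$ is bounded on $L^q$, $1<q<\infty$. Using a smooth radial partition of unity we write $K=\sum_sK_s$. Here $(K_s)$ is a bump family, $K_s$ is supported in $B(0,2^s)$, and $|\nabla^2K_s|\lesssim2^{-s(D+2)}$.

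\subsection{Quoted results}
The first result is used only for (ii)$\Rightarrow$(iii) on $\Z^D$ and in \S\ref{s:pw}.

\begin{theorem}[{\cite[Theorem 1.7, Corollary 1.10]{FK}}; see also \cite{BJT} for $\R^D$]\label{FKthm}
Let $K$ be a standard kernel, $d\ge1$, $1<p<\infty$ and $2<\varrho<\infty$. Take the $\varrho$-variation in $t$ of $\int_{|y|>t}f(x-y)e(P(y))K(y)\,dy$, and then the supremum over real polynomials $P$ of degree at most $d$. The resulting operator is bounded on $L^p(\G)$. So is $\Ca_\Theta$ for the group $\Theta$ of these polynomial phases.
\end{theorem}

\begin{lemma}[{\cite[VIII, \S2.2, Proposition 5]{S}}]\label{vdc}
Let $\Phi$ be real and bounded in $C^{k+1}$ on a fixed ball, with $|\partial^\gamma\Phi|\gtrsim1$ there for some $|\gamma|=k\ge1$. For Lipschitz $A$ supported in that ball, $|\int e(\lambda\Phi)A|\lesssim\lambda^{-1/k}\|A\|_\Lip$.
\end{lemma}

We also use the sublevel set estimate for a non-zero polynomial $p$ of degree at most $d$ on a ball $B$ (see \cite{CW}):
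\begin{equation}\label{remez}
|\{y\in B:|p(y)|\le\epsilon\sup\nolimits_B|p|\}|\lesssim\epsilon^{1/d}|B|.
\end{equation}

\begin{lemma}[{\cite[Lemma 4.1]{T}}]\label{tits}
Let $F$ be a finitely generated field, and let $u\in F^\times$ have infinite order. There is an embedding $\iota$ of $F$ in a locally compact field with an absolute value, such that $|\iota(u)|\ne1$.
\end{lemma}

\section{Square Function Estimates}\label{s:sq}

Until the end of \S\ref{s:comp} we work on $\R^D$. Call a sequence of functions $(F_i)$ \emph{$\kappa$-Carleson} if
\[
\sum_{i\le k}\int_Q|F_i|^2\le\kappa^2|Q|\quad\text{for every }k\in\Z\text{ and every cube }Q\text{ of side }2^k.
\]
Then $(F_{i-j})_i$ is also $\kappa$-Carleson for each $j\ge0$.

\begin{lemma}\label{carl}
Let $(F_i)$ be $\kappa$-Carleson, $(\psi_i)$ a bump family, and $R$ a cube of side $2^{k_0}$. For $2\le q<\infty$,
\[
\Big\|\sup_{a\le b\le k_0}\Big|\sum_{i=a}^b\psi_i*F_i\Big|\Big\|_{L^q(R)}\lesssim_q\kappa|R|^{1/q}.
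\]
\end{lemma}

\begin{proof}
We may assume that finitely many $F_i$ are non-zero, that these have $i\le k_0$, and that they are supported in $CR$. Put $h:=\sum_i\psi_i*F_i$. Since $\sum_i|\widehat{\psi_i}|^2\lesssim1$, Plancherel's theorem gives $\|h\|_2\lesssim\kappa|R|^{1/2}$. For the same reason, on a cube $Q$ of side $2^k$,
\[
\Big\|\sum_{i\le k}\psi_i*F_i\Big\|_{L^2(Q)}^2\lesssim\sum_{i\le k}\int_{CQ}|F_i|^2\lesssim\kappa^2|Q|.
\]
Also $|\nabla\psi_i*F_i|\lesssim2^{-i}\kappa$ everywhere. Hence, for $x\in Q$,
\[
\frac1{|Q|}\int_Q\Big|h(y)-\sum_{i>k}\psi_i*F_i(x)\Big|\,dy\lesssim\kappa.
\]
This shows that $\|h\|_{\mathrm{BMO}}\lesssim\kappa$, so that $\|h\|_q\lesssim_q\kappa|R|^{1/q}$. It also shows that every tail $\sum_{i>k}\psi_i*F_i$ is at most $Mh+C\kappa$ in modulus.
\end{proof}

Fix an even real $\nu^{1/2}\in C_c^\infty(B(0,1))$ whose square $\nu$ has integral one. For $\nu$, and for $\varphi,\rho$ below, a subscript denotes dilation: $\nu_i:=2^{-iD}\nu(2^{-i}\cdot)$. Let $\varphi$ be the infinite convolution of the $\nu_i$, $i\le0$. It is smooth and supported in $B(0,2)$, and $\varphi_i=\nu_i*\varphi_{i-1}$. Given a locally integrable $g$, set
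\[
u_i:=\varphi_i*g,\qquad G_i:=2^i\nabla u_i.
\]
The function $\nu_1-\nu_2*\nu_1$ has integral zero. It is therefore the divergence of a smooth vector field $\rho$ supported in $B(0,7)$, and
\begin{equation}\label{incr}
u_{i+1}-u_{i+2}=\rho_i*G_i,
\end{equation}
with the components summed. The gradients $G_i$ carry little energy where the averages are small.

\begin{lemma}\label{loctime}
Suppose $Mg\le1$ on a set $Z$. For $\epsilon>0$ and $J\ge0$, let
\[
W_i:=\{y:\ |u_{i-1}|\le\epsilon\text{ on }B(y,2^i),\ \operatorname{dist}(y,Z)\le2^{i+J+3}\}.
\]
Then $(G_i\mathbf 1_{W_i})$ is $\kappa$-Carleson with $\kappa^2\lesssim2^{JD}\epsilon$.
\end{lemma}

\begin{proof}
Define a convex function on $\C$ by $\Phi(z):=|z|^2/\epsilon$ for $|z|\le\epsilon$, and $\Phi(z):=2|z|-\epsilon$ otherwise. Then $0\le\Phi(z)\le2|z|$. By Jensen's inequality,
\[
E_i:=\nu_i*\Phi(u_{i-1})-\Phi(u_i)\ge0.
\]
We have $\int\nabla\nu=0$ and $\int|\nabla\nu|^2/\nu<\infty$. So for $y\in W_i$, Cauchy--Schwarz gives
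\[
|G_i(y)|^2\lesssim\int|u_{i-1}(y-z)-u_i(y)|^2\nu_i(z)\,dz=\epsilon E_i(y).
\]
Let $Q$ have side $2^k$. We may assume that it meets some $W_i$ with $i\le k$. Then $\int_{CQ}|g|\lesssim2^{JD}|Q|$. Choose $\mathbf 1_Q\le\chi\le\mathbf 1_{3Q}$ with $|\nabla\chi|\lesssim2^{-k}$. For any $i_0<k$,
\[
\sum_{i=i_0+1}^k\int\chi E_i=\int\chi\Phi(u_{i_0})-\int\chi\Phi(u_k)+\sum_{i=i_0+1}^k\int(\nu_i*\chi-\chi)\Phi(u_{i-1}).
\]
Since $|\nu_i*\chi-\chi|\lesssim2^{i-k}$, the right side is $\lesssim\int_{CQ}|g|$.
\end{proof}

\section{A Key Maximal Inequality}\label{s:max}

Fix $1<r\le2$, a function $f\in L^r_{\rm loc}$, and a dyadic cube $R_0$ of side $2^{s_0}$. Put
\[
Z:=\{M_rf\le1\},
\]
a closed set which we assume to meet $R_0$. For a dyadic cube $R\subset R_0$ of side $2^k$ and a bump family $\psi$, write
\[
\psi_R^*g:=\sup_{a\le b\le k}\Big|\sum_{s=a}^b\psi_s*g\Big|.
\]
Let $K_R^\delta g(x)$ be defined like $K_R^*g(x)$, but using only those pairs $a\le b$ for which
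\begin{equation}\label{small}
\sigma_s(g,x)\le\delta\qquad(a\le s\le b).
\end{equation}
The following is our version of \cite[Proposition 4.1]{FK}. Set $\eta:=1/(2D+4)$.

\begin{proposition}\label{key}
There is a function $\Ma\ge0$, depending only on $f,r,R_0$, with $\int_{Z\cap R_0}\Ma\lesssim|R_0|$ and the following property. Let $|g|\le|f|$, let $R\subset R_0$ be dyadic, let $\psi$ be a bump family, and let $\delta>0$. Then there is $Y\ge0$, with $\|Y\|_{L^q(R)}\lesssim_q|R|^{1/q}$ for all $2\le q<\infty$, such that on $Z\cap R$
\begin{align}
\psi_R^*g&\lesssim\Ma+Y,\label{keya}\\
K_R^\delta g&\lesssim\delta^\eta(\Ma+Y).\label{keyb}
\end{align}
\end{proposition}

\begin{proof}
Let $\{L\}$ be the Whitney cubes of the complement of $Z$. Write $g=g_0+\sum_Lb_L$, where $|g_0|\lesssim1$, and $b_L$ is supported in $L$, has mean zero, and satisfies $\|b_L\|_1\lesssim|L|$. For $x\in Z$,
\[
\sum_L\sum_{s\le s_0}|\psi_s*b_L(x)|\lesssim\sum_{L:\,\operatorname{dist}(x,L)\le10\cdot2^{s_0}}\frac{|L|\operatorname{diam}L}{\operatorname{dist}(x,L)^{D+1}}=:\Ma(x).
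\]
Here $\operatorname{dist}(x,L)\ge\operatorname{diam}L$. If $x\in R_0$, the cubes in the last sum therefore lie in $CR_0$, and $\int_{Z\cap R_0}\Ma\lesssim\sum_{L\subset CR_0}|L|\lesssim|R_0|$. Taking $Y=\psi_R^*(g_0\mathbf 1_{CR})$ proves \eqref{keya}, and hence \eqref{keyb} for $\delta\ge1$.

Let $\delta<1$, and choose an integer $J\ge0$ with $2^J\approx\delta^{-1/(2D+3)}$. Suppose that $x\in Z\cap R$ and $a\le b\le k$ satisfy \eqref{small}. By \eqref{incr}, for $a\le s\le b$,
\begin{equation}\label{three}
K_s*g=(K_s-K_s*\varphi_{s-J+1})*g+\sum_{i=s-J}^b(K_s*\rho_i)*G_i+K_s*u_{b+2}.
\end{equation}
We sum each of the three terms over $s$.

The kernels $2^J(K_s-K_s*\varphi_{s-J+1})$ form a bump family. By \eqref{keya}, the first term contributes $O(2^{-J}(\Ma+Y))$.

Since $\sigma_b(g,x)\le\delta$, we have $|\nabla u_{b+2}|\lesssim2^{-b}\delta$ on $B(x,2^b)$. So the last term is $O(2^{s-b}\delta)$ at $x$, and it contributes $O(\delta)$.

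For the middle term, fix $s,i$ and let $t:=\max(s,i)$. Then $a\le t\le b$ and $t-i\le J$. The value $(K_s*\rho_i)*G_i(x)$ involves $G_i(y)$ only for $|y-x|\le8\cdot2^t$. If $|y'-x|\le9\cdot2^t$, then $z\mapsto2^{tD}\varphi_{i-1}(y'-x-2^tz)$ is an amplitude of norm $O(2^{J(D+1)})$. Thus \eqref{small} at scale $t$ gives
\[
|u_{i-1}(y')|\le\epsilon:=C2^{J(D+1)}\delta.
\]
All the relevant $y$ therefore lie in the set $W_i$ of Lemma \ref{loctime}. We may replace $G_i$ by $F_i:=G_i\mathbf 1_{W_i}$, which does not depend on $x,a,b$. This sequence is $\kappa$-Carleson with
\[
\kappa\lesssim(2^{J(2D+1)}\delta)^{1/2}\approx\delta^{1/(2D+3)}.
\]
For $0\le j\le J$, the kernels $(K_s*\rho_{s-j})_s$ form a bump family. For $j\ge1$, so do $(2^jK_{i-j}*\rho_i)_i$, because $K_{i-j}$ has mean zero. The middle term contributes
\[
\sum_{j=0}^J\ \sum_{s=a}^b(K_s*\rho_{s-j})*F_{s-j}(x)+\sum_{j\ge1}\ \sum_{i=a+j}^b(K_{i-j}*\rho_i)*F_i(x).
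\]
By Lemma \ref{carl}, its supremum over $a\le b\le k$ has $L^q(R)$ norm $\lesssim_q(J+1)\kappa|R|^{1/q}$. Finally $2^{-J}+\delta+(J+1)\kappa\lesssim\delta^\eta$, which proves \eqref{keyb} after enlarging $Y$.
\end{proof}

\section{Few Modulations Correlate: A $TT^*$ Argument}\label{s:TT}

Keep the setting of \S\ref{s:max}. Put $V:=V(\Omega,d)$, and fix a lowest scale $-S$; no constant will depend on $S$. Let $0<\delta\le1/2$. A \emph{$\delta$-atom} is a function
\[
h(y)=e(P_h(y))A_h(2^{-s_h}(y-x_h)),\qquad\Big|\int fh\Big|>\delta|Q_h|,
\]
together with the data defining it. Here $P_h\in V$, $x_h\in Z\cap R_0$, $-S\le s_h\le s_0$, $A_h$ is an amplitude of norm at most $20^{-D}$, and $Q_h$ is the dyadic cube of side $2^{s_h}$ containing $x_h$.

\begin{proposition}\label{select}
There are $\beta$ with $\delta^C\le\beta<1/2$ and a finite family $\mathcal A_\delta$ of $\delta$-atoms such that
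\begin{equation}\label{pack}
\sum_{h'\in\mathcal A_\delta}|Q_{h'}|\le\delta^{-C}|R_0|,
\end{equation}
and for every $\delta$-atom $h$ there is $h'\in\mathcal A_\delta$ with $s_{h'}\ge s_h$ and $|\langle h,h'\rangle|>\beta|Q_h|$.
\end{proposition}

\begin{proof}
Let $H:=C\delta^{-1/(r-1)}$ and $f_H:=f\mathbf 1_{|f|\le H}$. Since $M_rf(x_h)\le1$, every $\delta$-atom satisfies $\int|f-f_H||h|\lesssim H^{1-r}|Q_h|$. For $C$ large this gives
\begin{equation}\label{trunc}
\Big|\int f_Hh\Big|\ge\tfrac12\delta|Q_h|.
\end{equation}
Put $\beta:=c\delta^2H^{-2}$ with $c$ small. By \eqref{trunc} and Cauchy--Schwarz, $\langle h,h\rangle>\beta|Q_h|$.

Call a finite family of $\delta$-atoms \emph{separated} if distinct members satisfy $|\langle h,h'\rangle|\le\beta\min(|Q_h|,|Q_{h'}|)$. For such a family let
\[
\mathcal K:=\max_{Q\text{ dyadic}}\frac1{|Q|}\sum_{Q_h\subset Q}|Q_h|,
\]
and let $Q$ attain the maximum. For suitable unimodular constants $c_h$, \eqref{trunc} gives
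\[
\delta\mathcal K|Q|\lesssim H|Q|^{1/2}\Big\|\sum_{Q_h\subset Q}c_hh\Big\|_2.
\]
If $s_h\le s_{h'}$ and the supports of $h,h'$ meet, then $Q_h$ lies in one of $O(1)$ dyadic cubes of the size of $Q_{h'}$. Expanding the square, we obtain
\[
\Big\|\sum_{Q_h\subset Q}c_hh\Big\|_2^2\lesssim\sum_{Q_{h'}\subset Q}(1+\beta\mathcal K)|Q_{h'}|=(1+\beta\mathcal K)\mathcal K|Q|.
\]
Thus $\mathcal K\lesssim H^2\delta^{-2}(1+\beta\mathcal K)$. For $c$ small, $\mathcal K\lesssim H^2\delta^{-2}$, so every separated family satisfies \eqref{pack}.

Now run through the scales from $s_0$ down to $-S$. At each scale add atoms, one at a time, for as long as the family can be kept separated. By \eqref{pack} this terminates. An atom which was not added correlates with a selected atom of equal or larger scale, and a selected atom correlates with itself.
\end{proof}

\section{Approximations}\label{s:app}

Choose $\omega_1,\dots,\omega_m$ representing the non-zero elements of $\Omega$ up to sign. Let $\Psi_1,\dots,\Psi_{2m}$ list the functions $\cos(2\pi\omega_j\cdot y)$ and $\sin(2\pi\omega_j\cdot y)$. Each $P\in V$ has a unique expansion
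\begin{equation}\label{expand}
P=p_0+\sum_{l=1}^{2m}p_l\Psi_l
\end{equation}
with real polynomials $p_l$ of degree at most $d$. For $\tau\in\R^{2m}$ and $k\in\Z^m$ write
\[
\tau\cdot\Psi:=\sum_l\tau_l\Psi_l,\qquad\ell_k(y):=\sum_jk_j\,\omega_j\cdot y.
\]
We measure the oscillation of a phase by
\[
N_s(P,x):=2^s\sup_{B(x,10\cdot2^s)}|\nabla P|.
\]

\begin{lemma}\label{local}
For $P\in V$, $x\in\R^D$, $s\le0$, and any amplitude $A$,
\[
\Big|\int e(P(x+2^sy))A(y)\,dy\Big|\lesssim(1+N_s(P,x))^{-c}\|A\|_\Lip.
\]
If $P$ is a polynomial of degree at most $d$, this holds for all $s$.
\end{lemma}

\begin{proof}
Since $V$ is a finite-dimensional space of analytic functions, there is $n$ such that $\max_{1\le|\gamma|\le n}|\partial^\gamma P(0)|$ is a norm on $V$ modulo constants. By translation invariance, for all $z$,
\[
\sup_{B(z,30)}\max_{|\gamma|=n+1}|\partial^\gamma P|\lesssim\max_{1\le|\gamma|\le n}|\partial^\gamma P(z)|.
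\]
Put $\tilde P(y):=P(x+2^sy)-P(x)$ and $\lambda(y):=\max_{1\le|\gamma|\le n}|\partial^\gamma\tilde P(y)|$. As $2^s\le1$, the derivatives of $\tilde P$ of order $n+1$ are $O(\lambda(y))$ on $B(y,30)$. Taylor's theorem then gives $\lambda(y)\approx\lambda(0)$ on $B(0,11)$. In particular $N_s(P,x)\lesssim\lambda(0)$, and we may assume $\lambda(0)\ge1$.

On this ball $\tilde P/\lambda(0)$ is bounded in $C^{n+1}$, and at each point one of its derivatives of order between $1$ and $n$ is $\gtrsim1$ in modulus. A partition of unity and Lemma \ref{vdc} give the first claim. The second follows by dilation.
\end{proof}

At large scales, a large coefficient of any $\Psi_l$ forces cancellation.

\begin{lemma}\label{large}
Let $P\in V$, $s\ge0$, and $\Lambda:=\max_{l\ge1}\sup_{B(x,10\cdot2^s)}|p_l|$. If $\chi$ is supported in $B(x,10\cdot2^s)$ and $|\chi|+|\nabla\chi|\lesssim1$, then
\[
\Big|\int e(P)\chi\Big|\lesssim2^{sD}(1+\Lambda)^{-c}.
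\]
\end{lemma}

\begin{proof}
For $l\ge1$ the linear functional $P\mapsto p_l(0)$ vanishes on constants, so $|p_l(0)|\lesssim N_0(P,0)$. Apply this to $P(\cdot+z)$. Its cosine and sine coefficients of frequency $\omega_j$ at $0$ are a rotation of those of $P$ at $z$. Hence $|p_l(z)|\lesssim N_0(P,z)$ for every $z$.

Write $\chi=\int\chi\,\nu(\cdot-z)\,dz$ and use Lemma \ref{local} at scale $0$. For each $l\ge1$,
\[
\Big|\int e(P)\chi\Big|\lesssim\int_{B(x,11\cdot2^s)}(1+|p_l(z)|)^{-c}\,dz.
\]
Choose $l$ attaining $\Lambda$, split according to whether $|p_l(z)|\le\Lambda^{1/2}$, and use \eqref{remez}.
\end{proof}

We can now prove the inverse theorem.

\begin{proposition}\label{inverse}
Let $P\in V$, $x\in\R^D$, $s\in\Z$ and $0<\beta<1/2$. Suppose
\[
\Big|\int e(P(x+2^sy))A(y)\,dy\Big|>\beta
\]
for an amplitude with $\|A\|_\Lip\le1$. Then there are $k\in\Z^m$ and $\tau\in\R^{2m}$ with $|k|,|\tau|\le\beta^{-C}$, and $c_0\in\R$, such that
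\[
|P(y)-c_0-\ell_k(y)-\tau\cdot\Psi(y)|\le\beta^{-C}2^{-s}|y-x|,\qquad y\in B(x,10\cdot2^s).
\]
\end{proposition}

\begin{proof}
If $s\le0$ or $m=0$, Lemma \ref{local} gives $N_s(P,x)\le\beta^{-C}$, and we take $k=0$, $\tau=0$.

Otherwise Lemma \ref{large} gives $\Lambda\le\beta^{-C}$. By equivalence of norms on polynomials, $|\nabla p_l|\lesssim2^{-s}\beta^{-C}$ on $B:=B(x,10\cdot2^s)$ for $l\ge1$. In $e(\sum_{l\ge1}p_l(y)\Psi_l(y))$, replace each argument $\omega_j\cdot y$ by an independent variable $t_j\in\R/\Z$. Expand in a Fourier series in $t$, and substitute back. This gives
\[
e(P)=\sum_{k\in\Z^m}a_k\,e(p_0-\ell_k),\qquad|a_k|+2^s|\nabla a_k|\le\beta^{-C}(1+|k|)^{-m-1}\ \text{ on }B.
\]
The bound follows from $m+1$ integrations by parts in $t$. The polynomial case of Lemma \ref{local} now yields
\[
\beta\le\beta^{-C}\sum_k(1+|k|)^{-m-1}\big(1+N_s(p_0-\ell_k,x)\big)^{-c}.
\]
After increasing $C$, some $k$ with $|k|\le\beta^{-C}$ must therefore have $N_s(p_0-\ell_k,x)\le\beta^{-C}$. Take this $k$, together with $\tau_l:=p_l(x)$ and $c_0:=p_0(x)-\ell_k(x)$, and apply the mean value theorem to $p_0-\ell_k$ and to the $p_l$.
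\end{proof}

\section{Completing the Proof, (ii)$\Rightarrow$(iii)}\label{s:comp}

\subsection{The local estimate}
We keep the setting of \S\ref{s:max}, and set $K_s:=0$ for $|s|>S$.

\begin{proposition}\label{localest}
We have
\[
\int_{Z\cap R_0}\sup_{P\in V}K_{R_0}^*(e(P)f)\lesssim|R_0|.
\]
\end{proposition}

\begin{proof}
Fix $x\in Z\cap R_0$ and $P\in V$. For $n\ge0$ let $b_n$ be the largest $s\in[-S,s_0]$ with $\sigma_s(e(P)f,x)>2^{-n}$, or $-\infty$ if there is none. Then $b_0=-\infty$ and $(b_n)$ is non-decreasing. A scale in $[-S,s_0]$ which exceeds every $b_n$ has size zero and contributes nothing.

Fix $n\ge1$ and put $\delta:=2^{-n}$. We claim that for every interval of scales $I\subset(b_{n-1},b_n]\cap[-S,s_0]$,
\begin{equation}\label{level}
\Big|\sum_{s\in I}K_s*(e(P)f)(x)\Big|\lesssim\delta^\eta\big(1+\Ma(x)+Y_n(x)\big),
\end{equation}
where the function $Y_n$ does not depend on $P$ or $I$, and
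\begin{equation}\label{Yn}
\|Y_n\|_{L^q(R_0)}\lesssim_q\delta^{-C_2/q}|R_0|^{1/q},\qquad2\le q<\infty,
\end{equation}
with $C_2$ independent of $q$. Taking $q\ge2C_2/\eta$, summing in $n$ and integrating then proves the proposition.

We may assume that $I$ is non-empty. Put $b:=b_n$. There is a $\delta$-atom $h$ with $(P_h,x_h,s_h)=(P,x,b)$. Let $h'\in\mathcal A_\delta$ be given by Proposition \ref{select}. Since $s_{h'}\ge b$, the product of the cutoffs in $h$ and $\overline{h'}$ is an amplitude at scale $b$ of norm at most $1$. Apply Proposition \ref{inverse} to $P-P_{h'}$. We obtain $|k|,|\tau|\le\delta^{-C_1}$ such that $P':=P_{h'}+\ell_k+\tau\cdot\Psi$ satisfies
\begin{equation}\label{close}
|e(P)-e(c_0)e(P')|\lesssim\delta^{-C_1}2^{s-b}\quad\text{on }B(x,10\cdot2^s),\qquad s\le b.
\end{equation}

Every $s\in I$ has $\sigma_s(e(P)f,x)\le2\delta$. The scales in $I$ with $s>b-(C_1+1)n$ therefore contribute $O(n\delta)$ to \eqref{level}. Let $I'$ consist of the remaining scales. By \eqref{close} and $Mf(x)\le1$, replacing $e(P)$ by $e(c_0)e(P')$ on $I'$ costs $O(\delta)$ in total, and $\sigma_s(e(P')f,x)\lesssim\delta$ for $s\in I'$.

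Choose $\tau^0\in\delta\Z^{2m}$ with $\max_l|\tau_l-\tau_l^0|\le\delta$, and put
\[
g:=e(P_{h'}+\ell_k+\tau^0\cdot\Psi)f.
\]
Then $|g-e(P')f|\lesssim\delta|f|$, so $\sigma_s(g,x)\le C\delta$ on $I'$. This error cannot be summed scale by scale, since $I'$ may be arbitrarily long. Instead we expand
\[
e(P')f=g+\sum_{\gamma\neq0}\frac{(2\pi i)^{|\gamma|}(\tau-\tau^0)^\gamma}{\gamma!}\,\Psi^\gamma g,\qquad\Psi^\gamma:=\prod_l\Psi_l^{\gamma_l}.
\]
Let $R\subset R_0$ be the dyadic cube of side $2^{s_{h'}}$ containing $x$. Since $|\Psi^\gamma g|\le|f|$, Proposition \ref{key} gives
\begin{align*}
\Big|\sum_{s\in I'}K_s*(e(P')f)(x)\Big|&\le K_R^{C\delta}g(x)+\delta\sum_{\gamma\neq0}\frac{(2\pi)^{|\gamma|}}{\gamma!}K_R^*(\Psi^\gamma g)(x)\\
&\lesssim\delta^\eta\big(\Ma(x)+Y_{h',R,k,\tau^0}(x)\big),
\end{align*}
where $\|Y_{h',R,k,\tau^0}\|_{L^q(R)}\lesssim_q|R|^{1/q}$.

The supports of $h$ and $h'$ meet, so each $h'$ allows only $O(1)$ cubes $R$. There are at most $\delta^{-C}$ possible pairs $(k,\tau^0)$. Let $Y_n$ be the maximum of $\mathbf 1_RY_{h',R,k,\tau^0}$ over all these choices. Bounding $Y_n^q$ by the sum of the $q$th powers, and using \eqref{pack}, proves \eqref{Yn}.
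\end{proof}

\subsection{The global estimate}
Let $1<p<\infty$, choose $1<r<\min(p,2)$, and put
\[
\mathcal Tf:=\sup_{P\in V}\sup_{a\le b}\Big|\sum_{s=a}^bK_s*(e(P)f)\Big|.
\]
For $f\in L^p$ this function is lower semicontinuous. It lies in $L^p$, because only finitely many scales occur.

Let $R_0$, of side $2^{s_0}$, be a Whitney cube of $\{\mathcal Tf>\lambda\}$. Choose $x'$ within distance $O(2^{s_0})$ of $R_0$ with $\mathcal Tf(x')\le\lambda$. For $x\in R_0$ and $s>s_0$, the values of $K_s*(e(P)f)$ at $x$ and $x'$ differ by $O(2^{s_0-s}Mf(x))$. Therefore
\[
\mathcal Tf(x)\le\lambda+CMf(x)+\sup_{P\in V}K_{R_0}^*(e(P)f)(x).
\]
Apply Proposition \ref{localest} to $f/(\epsilon\lambda)$, use Chebyshev's inequality, and sum over $R_0$. For small $\epsilon$ we get
\[
|\{\mathcal Tf>2\lambda,\ M_rf\le\epsilon\lambda\}|\lesssim\epsilon|\{\mathcal Tf>\lambda\}|.
\]
Integrating in $\lambda$ gives $\|\mathcal Tf\|_p\lesssim_p\|M_rf\|_p\lesssim_p\|f\|_p$, uniformly in $S$. We let $S\to\infty$.

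The space $V$ is invariant under $P\mapsto P(x-\cdot)$, so the modulation in $\Ca_\Theta$ can be moved onto $f$. Sharp and smooth truncations differ by $O(Mf)$. Thus $\Ca_\Theta f\le\mathcal Tf+CMf$, which proves (ii)$\Rightarrow$(iii) on $\R^D$.

On $\Z^D$, choose an integer $q\ge1$ with $q\Omega\subset\Z^D$. Each $\theta\in\Theta$ is a polynomial phase of degree at most $d$ on each coset of $q\Z^D$. The indicator of a coset is an average of characters. So $\theta$ is a linear combination of polynomial phases of degree at most $d$, with coefficients of total modulus at most $q^D$, and Theorem \ref{FKthm} applies.

\section{The Converse: Averaging to a Half-Space}\label{s:conv}

To see that (iii)$\Rightarrow$(i), take $K(y)=y_j/|y|^{D+1}$ and $f=\mathbf 1_{\{|y|\le2b\}}$. For $|x|\le b$, the function $\Ca_\Theta f(x)$ dominates the $j$th component of the integral in (i). It remains to prove (i)$\Rightarrow$(ii). On the lattice this is contained in Theorem \ref{dich}.

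\subsection{The lattice}
\begin{proof}[Proof of Theorem \ref{dich}]
The upper bound is trivial. In the ring $\mathcal R:=\Z[u_1^{\pm1},\dots,u_D^{\pm1}]$ consider
\[
\mathfrak a:=\Big\{\sum_mc_mu^m:\ \prod_m\theta(m)^{c_m}=1\text{ for all }\theta\in\Theta\Big\}.
\]
Translation invariance makes $\mathfrak a$ an ideal. By Pontryagin duality, the pointwise closure $\overline\Theta$ consists of all unimodular functions which satisfy the relations in $\mathfrak a$.

Suppose that every $u_j$ is a root of unity modulo every prime ideal containing $\mathfrak a$. The ring is Noetherian, so the radical of $\mathfrak a$ is a finite intersection of such primes. Hence there are $q,n$ with $(u_j^q-1)^n\in\mathfrak a$ for all $j$. The phase of each $\theta\in\Theta$, viewed in $\R/\Z$, then has vanishing $n$th differences of step $q$ in every coordinate. By Newton's interpolation formula it agrees, on each coset of $q\Z^D$, with a real polynomial of degree at most $nD$. This is (ii), with $\Omega=q^{-1}\{0,\dots,q-1\}^D$, contrary to our assumption.

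So there is a prime $\mathfrak p\supset\mathfrak a$ modulo which some $u_j$ has infinite order. Apply Lemma \ref{tits} to the field of fractions of $\mathcal R/\mathfrak p$. We obtain a local field $\mathbf k$, a ring homomorphism $\iota:\mathcal R\to\mathbf k$ vanishing on $\mathfrak a$, and a vector $\alpha\in\R^D\setminus\{0\}$ with
\[
|\iota(u^m)|=e^{\alpha\cdot m}.
\]
Fix a non-trivial continuous additive character $\chi$ of $\mathbf k$. For each $\lambda\in\mathbf k$ the function
\[
\theta_\lambda(m):=\chi(\lambda\,\iota(u^m))
\]
satisfies the relations in $\mathfrak a$, and so belongs to $\overline\Theta$.

We now choose a probability measure $\mu$ on $\mathbf k$. If $\mathbf k$ is $\R$ or $\C$, with the usual absolute value, take the Gaussian with $\int\chi(\lambda z)\,d\mu(\lambda)=e^{-|z|^2}$. Otherwise take Haar measure on the annihilator of the ring of integers, for which this integral is $\mathbf 1_{|z|\le1}$. In both cases
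\[
\int\theta_\lambda(m)\,d\mu(\lambda)=\mathbf 1_{\alpha\cdot m\le0}+O(e^{-|\alpha\cdot m|}).
\]
Since $|t|e^{-|t|}\le1$ and $\sum_{m\ne0}|m|^{-D-1}<\infty$, it follows that
\[
\int\Re\big(-\alpha\cdot S_N(\theta_\lambda)\big)\,d\mu(\lambda)=\sum_{\substack{0<|m|\le N\\ \alpha\cdot m\le0}}\frac{|\alpha\cdot m|}{|m|^{D+1}}+O(1)\gtrsim_\alpha\log N
\]
for large $N$. As $S_N$ is continuous under pointwise convergence, this proves the lower bound. The integrand is $O_\alpha(\log N)$ uniformly in $\lambda$. By the reverse Fatou lemma, $\limsup_N|S_N(\theta_\lambda)|/\log N>0$ for a set of $\lambda$ of positive measure.
\end{proof}

\subsection{Euclidean space}
Assume (i) on $\R^D$, with supremum $B$. Let $\mathcal H$ be the set of measurable $h$ with $|h|\le1$ and
\[
\Big|\int_{a<|y|\le b}h(y)\frac y{|y|^{D+1}}\,dy\Big|\le B\qquad(0<a<b).
\]
This set is closed under dilations, averages and almost everywhere limits. Because $\int dt/t$ diverges,
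\begin{equation}\label{nostep}
c_1\mathbf 1_{\alpha\cdot y<0}+c_2\mathbf 1_{\alpha\cdot y>0}\notin\mathcal H\qquad(\alpha\ne0,\ c_1\ne c_2).
\end{equation}

\emph{Step 1: passing to a vector space.} Let $\overline\Theta\subset\mathcal H$ be the closure of $\Theta$ under locally uniform convergence. Let $V_1$ be the set of continuous real $P$ with $e(tP)\in\overline\Theta$ for all $t\in\R$. This is a closed, translation-invariant vector space. Each $\theta\in\Theta$ is $e(P)$ for some $P\in C^1$, and for $v\in\R^D$
\[
\big(\theta(\cdot+v/n)/\theta\big)^n\longrightarrow e(v\cdot\nabla P)
\]
locally uniformly. So the partial derivatives of $P$ lie in $V_1$. If $V_1\subset V(\Omega,d)$, then integrating each frequency separately gives $P\in V(\Omega,d+1)$, which is (ii).

The space $V_0:=V_1\cap C^\infty$ is closed under differentiation, and it is dense in $V_1$ by mollification. It therefore suffices to show that $V_0\subset V(\Omega,d)$ for some $\Omega,d$.

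\emph{Step 2: finite dimension.} Let $U_k$ be the space of degree $k$ Taylor polynomials at $0$ of those $P\in V_0$ with $P(y)=O(|y|^k)$. Its elements are homogeneous, and $U:=\bigoplus_kU_k$ is closed under differentiation. If $p=\sum p_k\in U$, and $P_k\in V_0$ has Taylor polynomial $p_k$, then
\[
\sum_k\epsilon^{-k}P_k(\epsilon y)\longrightarrow p(y)\qquad(\epsilon\to0).
\]
The left side is a dilate of an element of $V_0$. Hence $e(p)\in\mathcal H$ for every $p\in U$.

Suppose that $U$ is infinite-dimensional, and consider the homogeneous ideal
\[
\mathfrak b:=\{L\in\C[\xi_1,\dots,\xi_D]:L(\partial)p(0)=0\text{ for all }p\in U\}.
\]
It omits monomials of arbitrarily large degree. By the Nullstellensatz it has a common zero $\zeta\in\C^D\setminus\{0\}$. Multiplying $\zeta$ by $i$ if necessary, we may assume $\alpha:=\Re\zeta\ne0$.

For homogeneous $L\in\mathfrak b$ of degree $k$ we have $L(\partial)(\zeta\cdot y)^k=k!\,L(\zeta)=0$. By duality in the space of forms of degree $k$, it follows that $(\zeta\cdot y)^k\in U_k+iU_k$. Thus $\Re g(\zeta\cdot y)\in U$ for every complex polynomial $g$ of one variable. Runge's theorem provides polynomials $g_n$ which tend pointwise to $0$ on $\{\Re z<0\}$ and to $1/2$ on $\{\Re z>0\}$. So $\mathbf 1_{\alpha\cdot y<0}-\mathbf 1_{\alpha\cdot y>0}\in\mathcal H$, contradicting \eqref{nostep}.

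Hence $U_k=0$ for all $k\ge k_0$, say. Any $P\in V_0$ whose derivatives of order less than $k_0$ vanish at $0$ then has all its derivatives vanishing there. So the functionals $P\mapsto\partial^\gamma P(0)$ on $V_0$ span a finite-dimensional space. For each $j$ there is consequently a non-zero polynomial $L_j$ with $L_j(\partial_j)P(0)=0$ for all $P\in V_0$. By translation invariance, $L_j(\partial_j)P=0$ identically. Solving these ordinary differential equations, we find a finite set $\Sigma\subset\C^D$ and an integer $d$ such that every $P\in V_0$ has the form
\[
P(y)=\sum_{\zeta\in\Sigma}p_\zeta(y)e^{\zeta\cdot y},\qquad\deg p_\zeta\le d.
\]

\emph{Step 3: the exponents are imaginary.} Suppose $p_\zeta\ne0$ for some $P\in V_0$. A suitable constant-coefficient differential operator takes $P$ to $e^{\zeta\cdot y}$. So $\Re(\lambda e^{\zeta\cdot y})\in V_0$ for all $\lambda\in\C$. Averaging $e(\Re(\lambda e^{\zeta\cdot y}))$ over a complex Gaussian $\lambda$ of suitable variance shows that
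\[
\exp(-e^{2\alpha\cdot y})\in\mathcal H,\qquad\alpha:=\Re\zeta.
\]
If $\alpha\ne0$, dilates of this function tend to $\mathbf 1_{\alpha\cdot y<0}$ almost everywhere, contradicting \eqref{nostep}. Every exponent which occurs is therefore $2\pi i\omega$ with $\omega\in\R^D$. This gives $V_0\subset V(\Omega,d)$, and completes the proof of Theorem \ref{MAIN}. \qed

\section{Pointwise Convergence}\label{s:pw}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Write
\[
H_N^Pf(w):=\int_{1\le|y|\le N}f(T^yw)e(P(y))K(y)\,dy.
\]
Apply Calder\'on's transference principle \cite{Cal} to Theorem \ref{FKthm}. For almost every $w$, the quantity $H_N^Pf(w)$ converges for every polynomial $P$ of degree at most $d$, and it is bounded uniformly in $P$ and $N$. On $\Z^D$ this suffices, since each $\theta\in\Theta$ is a finite linear combination of such phases.

On $\R^D$, transferring Theorem \ref{MAIN} shows that $\sup_{P\in V}\sup_N|H_N^Pf|$ is bounded on $L^p(X)$, where $V=V(\Omega,d)$. The set of $f$ for which the conclusion holds is therefore closed in $L^p(X)$. So we may assume that $f=\int\nu_i(y)\,h\circ T^y\,dy$ with $h$ bounded. Then $y\mapsto f(T^yw)$ is bounded and Lipschitz for almost every $w$. Fix such a $w$, for which the statement about polynomials also holds. Expand $P\in V$ as in \eqref{expand}.

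If $p_1,\dots,p_{2m}$ are all constant, then $e(P)=\sum_ka_ke(p_0-\ell_k)$ with constants satisfying $\sum_k|a_k|<\infty$. The polynomial case and dominated convergence show that $H_N^Pf(w)$ converges.

Otherwise some $p_l$ with $l\ge1$ has $\sup_{B(0,2^s)}|p_l|\gtrsim_P2^s$ for all large $s$. Let $2^s\le N<N'\le2^{s+1}$. Smoothing the indicator of $\{N<|y|\le N'\}$ at unit scale changes $H_{N'}^Pf(w)-H_N^Pf(w)$ by $O_f(2^{-s})$. Lemma \ref{large} then gives
\[
|H_{N'}^Pf(w)-H_N^Pf(w)|\lesssim_{f,P}2^{-cs}.
\]
This is summable in $s$, so the limit exists in this case too.
\end{proof}

\end{document}
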